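\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{D}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\En}{\mathrm E}
\newcommand{\He}{\mathrm D}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Kato}{k}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\supp}{supp}
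\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\title[Kato limits without the strong Kato condition]{Structure of Kato limits without the strong Kato condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Gromov--Hausdorff limits of complete $n$-manifolds with a uniform Kato bound on the negative part of the Ricci curvature, and we impose no rate on this bound. We show that volumes converge to the Hausdorff $n$-measure. In the non-collapsed case, tangent cones are metric cones, the $k$-th singular stratum is $k$-rectifiable, and the quantitative strata satisfy the sharp Minkowski estimate. Under a mere Dynkin bound with constant less than $1/(n-2)$, we prove a Bishop--Gromov inequality with exponent $n$, and we recover the previous results after a bi-Lipschitz change of distance. For $n\ge4$, this change cannot be avoided.
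\end{abstract}

\maketitle

\section*{Introduction}

The purpose of this paper is to extend the structure theory of non-collapsed Ricci limit spaces, up to the rectifiability of the singular strata, to all non-collapsed Kato limits.\\

\textbf{Ricci limit spaces.} Along a non-collapsing sequence of manifolds with a common lower Ricci bound, the volume is continuous \cite{Col,CC}. J.~Cheeger and T.~Colding proved that the tangent cones of the limit are metric cones, and that the set $\cS^k$ of points where no tangent cone splits off $\R^{k+1}$ has dimension at most $k$ \cite{CC}. Two decades later, J.~Cheeger, W.~Jiang and A.~Naber showed that $\cS^k$ is $k$-rectifiable, and they obtained sharp volume bounds for its quantitative versions \cite{CJN}.\\

\textbf{Kato type bounds.} Let $(M^n,g)$, $n\ge2$, be a complete manifold with non-negative Laplacian $\Delta$ and volume measure $\nu_g$. Write $\Ric_-$ for the negative part of the lowest eigenvalue of the Ricci tensor, and set
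\[
\Kato_t(M,g)=\sup_{x\in M}\int_0^t (e^{-s\Delta}\Ric_-)(x)\di s .
\]
A sequence $(M_\alpha^n,g_\alpha,o_\alpha)$ satisfies a \emph{uniform Kato bound} if, for some non-decreasing function $f$,
\begin{equation}\label{UK}\tag{UK}
\Kato_t(M_\alpha,g_\alpha)\le f(t)\quad\text{for all }t\in(0,1],\qquad \lim_{t\to0}f(t)=0 .
\end{equation}
It is \emph{non-collapsing} if
\begin{equation}\label{NC}\tag{NC}
\nu_{g_\alpha}(B_1(o_\alpha))\ge v>0 .
\end{equation}

G.~Carron, I.~Mondello and D.~Tewodrose \cite{CMT1} proved volume convergence, conicality of tangent cones and the bound $\dim_\cH\cS^k\le k$ for closed manifolds satisfying \eqref{UK}, \eqref{NC} and the \emph{strong} Kato condition $\int_0^1\sqrt{f(t)}\di t/t<\infty$. In \cite{CMT2} they added that the singular set has codimension two and that regular points have bi-H\"older charts. In \cite{CMT3} they treated complete manifolds, and relaxed the strong condition to $\int_0^1f(t)\di t/t<\infty$, by means of a time change which produces an $\RCD$ space. The integral condition is there because these arguments lose an amount $\sqrt{f(r^2)}$, or $f(r^2)$, at each dyadic scale $r$.

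To our knowledge this restriction has not been removed. The recent work \cite{MP} concerns strong Kato limits, the volume comparison of \cite{Wu} needs a Kato type bound on a power of $\Ric_-$ larger than one, and \cite{BRRT} extends doubling and precompactness to tamed spaces. Note that even strong Kato limits may branch \cite{CMT4}, so they need not be $\RCD$ spaces.\\

\textbf{Main results.} A ball $B_s(x)$ is called \emph{$(k,\eps)$-symmetric} if it is at pointed Gromov--Hausdorff distance less than $\eps s$ from the ball of radius $s$ about the vertex of a metric cone $\R^k\times C(Z)$. For $r,R\ge0$ we define the closed set
\[
\cS^k_\eps(r,R)=\{x:\ B_s(x)\text{ is $(k+1,\eps)$-symmetric for no }s\in(r,R]\}.
\]
A set is \emph{$k$-rectifiable} if, up to an $\cH^k$-null set, it is a countable union of bi-Lipschitz images of subsets of $\R^k$. We write $B_r(E)$ for the $r$-neighborhood of $E$.

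\begin{thmA}\label{thm:A}
Let $(X,\dist,o)$ be the pointed Gromov--Hausdorff limit of complete manifolds $(M^n_\alpha,g_\alpha,o_\alpha)$ satisfying \eqref{UK}.
\begin{enumerate}
\item[\emph{(i)}] \textbf{Volume convergence.} If $x_\alpha\to x$ and $r>0$, then $\nu_{g_\alpha}(B_r(x_\alpha))\to\cH^n(B_r(x))$.
\end{enumerate}
If \eqref{NC} also holds, then we have the following.
\begin{enumerate}
\item[\emph{(ii)}] \textbf{Tangent cones.} Every tangent cone of $X$, endowed with $\cH^n$, is an $\RCD(0,n)$ metric cone.
\item[\emph{(iii)}] \textbf{Regularity.} $\cS^{n-1}=\cS^{n-2}$, and $\R^n$ is the only tangent cone at each point outside this set.
\item[\emph{(iv)}] \textbf{Stratification.} For $0\le k\le n-2$, the set $\cS^k$ is $k$-rectifiable, and at $\cH^k$-a.e.\ point of $\cS^k$ every tangent cone splits off $\R^k$. Moreover, for $\eps>0$ and $0<r\le R\le1$,
\[
\cH^n\big(B_r(\cS^k_\eps(r,R)\cap B_1(o))\big)\le C(n,f,v,\eps,R)\,r^{n-k}.
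\]
\item[\emph{(v)}] \textbf{Manifold structure.} Outside a closed $(n-2)$-rectifiable set of locally finite $\cH^{n-2}$-measure, $X$ is locally bi-H\"older homeomorphic to $\R^n$.
\end{enumerate}
\end{thmA}

Points (iv) and (v) go beyond \cite{CMT1,CMT2,CMT3} even under the strong Kato condition. Our other results do not require $\Kato_t$ to be small. When $n=2$, we read $1/(n-2)$ as $+\infty$.

\begin{thmA}\label{thm:B}
Let $(M^n,g)$ be complete, with $\Kato_{R^2}(M,g)\le\gamma<1/(n-2)$. Then for all $x\in M$ and $0<r\le R$,
\[
\frac{\nu_g(B_R(x))}{R^n}\le e^{C(n,\gamma)\Kato_{R^2}(M,g)}\,\frac{\nu_g(B_r(x))}{r^n}\,.
\]
\end{thmA}

One may then ask whether the assumption $f(t)\to0$ is needed in Theorem \ref{thm:A}.

\begin{thmA}\label{thm:C}
\emph{(a)} Let $(X,\dist,o)$ be the limit of complete manifolds $(M^n_\alpha,g_\alpha,o_\alpha)$ such that $\Kato_T(M_\alpha,g_\alpha)\le\gamma<1/(n-2)$ for some $T>0$. There are smooth functions $0\le h_\alpha\le C=C(n,\gamma)$ such that a subsequence of $(M_\alpha,e^{2h_\alpha}g_\alpha,o_\alpha)$ converges to $(X,\bar\dist,o)$, where $\dist\le\bar\dist\le e^C\dist$, and \emph{(i)} holds for this subsequence. Under \eqref{NC}, the space $(X,\bar\dist)$ satisfies \emph{(ii)--(iv)}, with a constant depending on $\gamma,T$ instead of $f$.

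\emph{(b)} For every $n\ge4$ and $\gamma>0$, there is a convergent non-collapsing sequence of metrics on the $n$-torus, with $\Kato_1\le\gamma$, for which volume convergence fails and all tangent cones of the limit are non-Euclidean normed spaces.
\end{thmA}

The threshold $1/(n-2)$ is that of the time change in \cite{CMT3}. We do not claim that it is optimal, and we do not address (b) in dimensions $2$ and $3$.\\

\textbf{Outline of proofs.} We apply the time change of \cite{CMT3} at a single scale. It yields a weighted manifold with Bakry--\'Emery curvature bounded below, whose potential $\phi$ is \emph{bounded}. Although the synthetic dimension exceeds $n$, the errors caused by $\phi$ are exact derivatives of bounded quantities, so they do not accumulate across scales. For the volume ratio, this observation is due to N.~Yang \cite{Yang}, after G.~Wei and W.~Wylie \cite{WW}, and it gives Theorem \ref{thm:B}. We show that the same happens for the entropy of G.~Perelman and L.~Ni \cite{Ni}: adding a multiple of the heat flow of $\phi$ makes the $n$-dimensional entropy monotone. The weighted entropy of X.-D.~Li \cite{Li} uses the synthetic dimension instead, and is unbounded at small scales. In contrast with \cite{WZ,ZZ}, we have no uniform pointwise or H\"older control on $d\phi$ or $\phi$.

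For (iv), we follow the analytic scheme of \cite{CJN}: splitting functions with an error linear in the entropy drop, decay of the Hessian, and non-degeneration. We prove the versions that we need. The neck decomposition is replaced by a stopping time on the density of an extremal measure, in the spirit of quantitative rectifiability \cite{DS,NV}.\\

\textbf{Outline of the paper.} Section \ref{s:prel} collects the results that we quote. Section \ref{s:time} reduces the problem to weighted manifolds and proves Theorem \ref{thm:B}. Sections \ref{s:vol}, \ref{s:cone} and \ref{s:strat} establish (i)--(iv) for limits of these weighted manifolds. Theorems \ref{thm:A} and \ref{thm:C} are deduced in Section \ref{s:end}.

\section{Preliminaries}\label{s:prel}

Manifolds are smooth, connected, complete and without boundary. We write $\mathbb B_r$ for the Euclidean ball of radius $r$ about the origin, $\omega_k$ for the volume of the unit ball of $\R^k$, and $\Gr(u)=(\langle du_a,du_b\rangle)_{a,b}$ for the Gram matrix of a map $u$ with values in $\R^k$. In compactness arguments we pass to subsequences without changing notation.

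\subsection{Weighted manifolds}
On $(M^n,g,\mu=e^{-\phi}\nu_g)$, with $\phi$ smooth, set $Lu=\Delta u+\langle d\phi,du\rangle=-\dv_\mu\nabla u$ and $\Ric_\phi=\Ric+\nabla d\phi$. Let $P_t=e^{-tL}$, with kernel $H$ relative to $\mu$. Bochner's formula reads
\[
\Gamma_2(u):=\langle dLu,du\rangle-\tfrac12L|du|^2=|\nabla du|^2+\Ric_\phi(du,du).
\]

\begin{D}
Fix $N>n$ and $A\ge0$. For $K\ge0$, the weighted manifold is \textbf{$K$-admissible} if
\[
\Ric_\phi\ge\frac{d\phi\otimes d\phi}{N-n}-Kg,\qquad 0\le\phi\le A,\qquad L\phi\ge|d\phi|^2-nK .
\]
It is \textbf{admissible} if this holds with $K=1$.
\end{D}

A $K$-admissible manifold is an $\RCD(-K,N)$ space. Its \emph{rescaling by $s$}, namely $(M,s^{-2}g,s^{-n}\mu)$, is $s^2K$-admissible. The quadratic expression $Q(u):=\Gamma_2(u)+K|du|^2$ satisfies
\begin{equation}\label{eq:Q}
Q(u)\ge|\nabla du|^2,\qquad Q(u)\ge(Lu)^2/N .
\end{equation}

\subsection{Facts about $\RCD$ spaces}
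The following statements hold on $\RCD(-1,N)$ spaces.

\smallskip
\textbf{(R1)} Balls of bounded radius satisfy uniform doubling and Poincar\'e inequalities, and harmonic functions satisfy the interior gradient estimate. Spheres are negligible, as in any locally doubling geodesic space. For $r\le2$ there is a cut-off function $\chi$, supported in $B_r(x)$ and equal to $1$ on $B_{r/2}(x)$, with $r|d\chi|+r^2|L\chi|\le C(N)$ \cite[Lemma 3.1]{MN}. Patching these over a net gives, for all $R\ge1$, compactly supported $\chi_R$ with $\mathbf 1_{B_R(x)}\le\chi_R\le1$ and $|d\chi_R|+|L\chi_R|\le C(N)$.

\smallskip
\textbf{(R2)} For $a\in(0,1]$ and $t\le1$, with $C=C(N,a)$, we have \cite{JLZ}
\[
H(t,x,y)\ge\frac{e^{-\frac{\dist^2(x,y)}{(4-a)t}}}{C\mu(B_{\sqrt t}(x))},\qquad
\big(H+\sqrt t\,|dH|\big)(t,x,y)\le\frac{Ce^{-\frac{\dist^2(x,y)}{(4+a)t}}}{\mu(B_{\sqrt t}(x))},
\]
the differential being taken in either variable.

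\smallskip
\textbf{(R3)} After normalizing the measures, the class is compact for pointed measured Gromov--Hausdorff convergence. Along a convergent sequence, the energies converge in the Mosco sense, the heat kernels converge locally uniformly, and the eigenvalues converge if the diameters are bounded \cite{GMS,AHT}. If $u_\alpha$ is bounded in $W^{1,2}(B_R(x_\alpha))$ and $Lu_\alpha$ is bounded in $L^2$, then a subsequence converges strongly in $W^{1,2}$ on smaller balls, and the Laplacians converge weakly. Strong $W^{1,2}$ convergence implies strong $L^1$ convergence of Gram matrices. A harmonic function on a ball of the limit is, on any smaller ball, such a limit of harmonic functions \cite{AH1,AH2}.

\smallskip
\textbf{(R4)} At almost every point, the measured tangent cone is unique and Euclidean. Up to a null set, the points where it is $\R^k$ are covered by countably many bi-Lipschitz images of subsets of $\R^k$ \cite{MN}.

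\smallskip
We also use three rigidity results.

\smallskip
\textbf{(R5)} If an $\RCD(0,N)$ space carries a harmonic map $u$ to $\R^k$ with $\Gr(u)=\Id$, then it is a product of metric measure spaces $\R^k\times Z$, and $u$ is the projection \cite[Lemma 1.21]{ABS}.

\smallskip
\textbf{(R6)} An $\RCD(0,n)$ space in which $\mu(B_r(y))/r^n$ is constant is a metric measure cone with vertex $y$ over an $\RCD(n-2,n-1)$ space of diameter at most $\pi$ \cite{DPG1}.

\smallskip
\textbf{(R7)} The pointed $\RCD(0,n)$ spaces with measure $\cH^n$ and $\cH^n(B_1(y))\ge v$ form a compact class, and their tangent cones are metric cones. They satisfy $\cH^n(B_r(y))\le\omega_nr^n$, and equality forces $B_{r/2}(y)$ to be Euclidean \cite{DPG2}.

\subsection{Harmonic functions on cones}
We call \emph{Ricci cone} a space $Y$ as in (R6) whose measure is a multiple of $\cH^n$. Write $Y=\R^k\times C(Z)$ with $k$ maximal. The vertices of $Y$ form the \emph{spine} $\R^k\times\{\text{tip}\}$, and the tangent cones at all other points split off $\R^{k+1}$. If $y$ is a vertex, then
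\begin{equation}\label{eq:coneH}
H(t,y,\cdot)=\frac{\omega_n}{\mu(B_1(y))}(4\pi t)^{-n/2}e^{-\dist^2(y,\cdot)/4t};
\end{equation}
see for instance \cite[Sections 5 and 6]{CMT1}. Let $z_1,\dots,z_k$ be the coordinates of the Euclidean factor.

\begin{lemma}\label{lem:gap}
There is $\eta=\eta(n,v,\eps)>0$ with the following property. Let $Y$ be a Ricci cone with vertex $y$ and spine $\R^k$. Assume that $\cH^n(B_1(y))\ge v$ and that $B_1(y)$ is not $(k+1,\eps)$-symmetric. Then every harmonic function of finite energy on $B_1(y)$ is the sum of an affine function of $z_1,\dots,z_k$ and of a function $w$ such that, for all $r\le1$ and $1\le a\le k$,
\[
\int_{B_r(y)}\langle dw,dz_a\rangle\di\mu=0,\qquad
\fint_{B_r(y)}|dw|^2\di\mu\le r^{2\eta}\fint_{B_1(y)}|dw|^2\di\mu .
\]
\end{lemma}

\begin{proof}
Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of the cross-section of $Y$, with orthonormal eigenfunctions $\psi_j$. By the Lichnerowicz--Obata theorem of \cite{Ket}, we have $\lambda_1\ge n-1$, and the eigenfunctions for $n-1$ are the restrictions of linear functions of $z_1,\dots,z_k$. (For $n=2$ the cross-section is a circle or an interval, and this is elementary.) Hence $\lambda_{k+1}>n-1$. The cones in the statement form a compact class by (R7), and $\lambda_{k+1}$ is continuous on it by (R3). So $\lambda_{k+1}\ge(1+\eta)(n-1+\eta)$ with a uniform $\eta>0$.

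By separation of variables, a harmonic function has an expansion $\sum c_jr^{p_j}\psi_j$, where $p_j\ge0$ and $p_j(p_j+n-2)=\lambda_j$; see \cite{Hua}. The terms are orthogonal for the energy of every $B_r(y)$. We take for $w$ the sum over $j>k$.
\end{proof}

\section{Manifolds with a Dynkin bound}\label{s:time}

The next construction is that of \cite{CMT3}. We go through it because we need three additional properties: the smoothness of $h$, the inequality for $L\phi$, and equicontinuity.

\begin{prop}\label{prop:time}
Assume that $\Kato_T(M^n,g)<\kappa\le\gamma<1/(n-2)$. There are $C=C(n,\gamma)$ and a smooth function $0\le h\le C\kappa$ such that $(M,e^{2h}g,e^{2h}\nu_g)$ is $(C\kappa/T)$-admissible, with $N=n+C\kappa$ and $A=C\kappa$. If $\Kato_t(M,g)\le f(t)$ as in \eqref{UK}, then $h$ has a modulus of continuity depending only on $n,\gamma,\kappa,T,f$.
\end{prop}

\begin{proof}
Choose a smooth $V$ with $\Ric_-\le V\le\Ric_-+(\kappa-\Kato_T)/T$. Set $a=(1+(n-2)\gamma)/2$ and $\lambda=a/\kappa$, so that $\lambda-(n-2)\ge1/(C\kappa)$. Fix $b>0$ with $a':=a/(1-e^{-b})<1$. Splitting the integral into intervals of length $T$, we see that
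\[
\mathcal Gu=\lambda\int_0^\infty e^{-bs/T}e^{-s\Delta}(Vu)\di s
\]
has norm at most $a'$ on $L^\infty$. Thus $\varphi=\sum_{j\ge0}\mathcal G^j1$ satisfies $1\le\varphi\le(1-a')^{-1}$ and $(\Delta+b/T)(\varphi-1)=\lambda V\varphi$. In particular $\varphi$ is smooth. With $h=\lambda^{-1}\log\varphi$ and $K=b/(\lambda T)$, we get
\[
\Delta h\ge V-K+\lambda|dh|^2 .
\]
For $\bar g=e^{2h}g$, the measure $e^{2h}\nu_g$ has potential $\phi=(n-2)h$, and $L=e^{-2h}\Delta$. The formulas for a conformal change give
\[
\Ric_{\bar g}+\nabla^{\bar g}d\phi=\Ric_g+(\Delta h)g-(n-2)\,dh\otimes dh\ge(\lambda-n+2)\,dh\otimes dh-K\bar g .
\]
Also $L\phi=(n-2)e^{-2h}\Delta h\ge|d\phi|^2_{\bar g}-nK$. This proves admissibility with $N=n+n^2/(\lambda-n+2)$.

For the last claim, write
\[
\varphi-1=\lambda\int_0^te^{-bs/T}e^{-s\Delta}(V\varphi)\di s+e^{-bt/T}e^{-t\Delta}(\varphi-1).
\]
The first term is at most $C(f(t)+t)$. Since $h$ is bounded, $(M,g)$ inherits the doubling and Poincar\'e inequalities of (R1), hence the parabolic Harnack inequality \cite{SC}. So for each fixed $t$ the second term is uniformly H\"older continuous.
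\end{proof}

The following comparison is essentially contained in \cite{Yang}.

\begin{prop}\label{prop:BG}
On a $K$-admissible manifold, for $0<r\le R$,
\[
\frac{\mu(B_R(x))}{R^n}\le e^{2A+KR^2/6}\,\frac{\mu(B_r(x))}{r^n}\,.
\]
In particular $\mu(B_R(x))\le e^{2A+KR^2/6}\omega_nR^n$.
\end{prop}

\begin{proof}
Along a minimizing geodesic from $x$, let $J(r)$ be the Riemannian volume density in polar coordinates, and let $m=J'/J$. The Riccati inequality $m'\le-m^2/(n-1)+\phi''+K$ gives $(r^2m)'\le n-1+r^2(\phi''+K)$. Integrating, and integrating by parts twice, we find
\[
\big(\log(r^{1-n}Je^{-\phi})\big)'=m-\phi'-\frac{n-1}r\le-2\Big(\frac1r\int_0^r\phi\Big)'+\frac{Kr}3 .
\]
So the function $j=r^{1-n}Je^{-\phi}$, extended by zero past the cut locus, satisfies $j(uR)\le e^{2A+KR^2/6}j(ur)$ for $u\in(0,1)$. Integrate against $u^{n-1}\di u$ and over all directions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
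Increase $\gamma$ slightly and apply Proposition \ref{prop:time} with $T=R^2$. We have $\nu_g\le\mu\le e^{2C\kappa}\nu_g$, $B^{\bar g}_r(x)\subset B_r(x)$ and $B_R(x)\subset B^{\bar g}_{e^{C\kappa}R}(x)$. Proposition \ref{prop:BG} therefore gives the inequality with a constant $e^{C'(n,\gamma)\kappa}$. Let $\kappa\downarrow\Kato_{R^2}(M,g)$.
\end{proof}

\section{Volume continuity}\label{s:vol}

In this section collapsing is allowed. We adapt the degree argument of \cite{CC,Che}.

\begin{lemma}\label{lem:degree}
Let $M_\alpha$ be $K_\alpha$-admissible, with $K_\alpha\to0$. Assume that, for some constants $c_\alpha>0$, the spaces $(M_\alpha,g_\alpha,c_\alpha\mu_\alpha,p_\alpha)$ converge to $(Y,\cH^n,p)$, where $Y$ is $\R^n$ or a closed half-space of $\R^n$. Then $Y=\R^n$ and $\nu_{g_\alpha}(B_1(p_\alpha))\to\omega_n$.
\end{lemma}

\begin{proof}
Moving the base points if $Y$ is a half-space, we may assume that $p=0$ and $\mathbb B_{10}\subset Y$. By (R1) and (R3), there are uniformly Lipschitz harmonic maps $u_\alpha:B_5(p_\alpha)\to\R^n$ converging to the identity, with $\fint_{B_5(p_\alpha)}|\Gr(u_\alpha)-\Id|\to0$. The maximal inequality provides $\eps_\alpha\to0$ and sets $\Omega_\alpha\subset B_1(p_\alpha)$, of relative measure tending to $1$, such that
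\[
\fint_{B_r(x)}|\Gr(u_\alpha)-\Id|\di\mu_\alpha\le\eps_\alpha\qquad\text{for all }x\in\Omega_\alpha,\ r\le1 .
\]
In particular $du_\alpha$ is invertible on $\Omega_\alpha$ for large $\alpha$.

We claim that, for large $\alpha$, each $x\in\Omega_\alpha$ is the only preimage of $u_\alpha(x)$ in $B_4(p_\alpha)$. Otherwise $u_\alpha(x_\alpha)=u_\alpha(y_\alpha)$ with $x_\alpha\in\Omega_\alpha$ and $0<r_\alpha=\dist(x_\alpha,y_\alpha)\to0$. Rescale the spaces and the maps by $r_\alpha$, and normalize the measures. By (R5), the limit is a product $\R^n\times Z$ in which two points at distance $1$ have the same projection to $\R^n$. By Proposition \ref{prop:BG}, the limit measure has positive lower $n$-density everywhere, so every point of $Z$ is an atom. As $Z$ is geodesic, it is a single point. This contradiction proves the claim.

Fix $R>5$. Using a partition of unity, we find continuous maps $\Phi_\alpha:\bar B_R(p_\alpha)\to\R^n$, equal to $u_\alpha$ on $B_3(p_\alpha)$, which converge uniformly to the inclusion of $Y$. For large $\alpha$, the set $\Phi_\alpha(\partial B_R(p_\alpha))$ misses $\mathbb B_{R-1}$, so the degree modulo $2$ is constant over $\mathbb B_{R-1}$. By the claim it equals $1$. Hence the image of $\Phi_\alpha$ contains $\mathbb B_{R-1}$. Since $R$ is arbitrary, $Y=\R^n$.

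It also follows that $\mathbb B_{1-o(1)}\subset u_\alpha(B_1(p_\alpha))\subset\mathbb B_{1+o(1)}$. The area formula on $B_1(p_\alpha)$ gives $\liminf\nu_{g_\alpha}(B_1(p_\alpha))\ge\omega_n$. On $\Omega_\alpha$, where $u_\alpha$ is injective, it gives $\limsup\nu_{g_\alpha}(B_1(p_\alpha))\le\omega_n$.
\end{proof}

\begin{theorem}\label{thm:vol}
If admissible manifolds $(M_\alpha,g_\alpha,o_\alpha)$ converge to $(X,\dist,o)$, then $\nu_{g_\alpha}$ converges weakly to $\cH^n$, and the volumes of balls converge.
\end{theorem}

\begin{proof}
Along a subsequence, $\mu_\alpha(B_1(o_\alpha))\to c\in[0,\infty)$, the measures $\mu_\alpha/\mu_\alpha(B_1(o_\alpha))$ converge to some $m$, and $\nu_{g_\alpha}$ converges to some $\nu$ with $cm\le\nu\le e^Acm$. Spheres are $\nu$-negligible, so it suffices to show that $\nu=\cH^n$.

By Proposition \ref{prop:BG}, as $r\to0$ the ratio $m(B_r(x))/r^n$ either tends to $+\infty$ or stays between two positive constants. Let $X_0$ be the set where the second case occurs. The Vitali covering lemma gives $\cH^n(X\setminus X_0)=0$ and $\cH^n\ll m$. At $m$-a.e.\ $x\in X_0$, the Euclidean tangent cone of (R4) must have dimension $n$. At such a point, Lemma \ref{lem:degree} and a diagonal argument yield
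\begin{equation}\label{eq:dens}
\lim_{r\to0}\frac{\nu(B_r(x))}{\omega_nr^n}=1 .
\end{equation}

If $c=0$, then $\nu=0$, so $m(X_0)=0$ and $\cH^n=0$. If $c>0$, then $\nu$ is locally Ahlfors $n$-regular, hence locally comparable to $\cH^n$, and $X$ is $n$-rectifiable by (R4). By Kirchheim's theorem \cite{Kir}, $\cH^n$ also satisfies \eqref{eq:dens} almost everywhere. The Lebesgue differentiation theorem gives $\nu=\cH^n$.
\end{proof}

\section{Entropy and tangent cones}\label{s:cone}

Fix $v>0$. Let $\cM$ be the class of pointed admissible manifolds with $\mu(B_1(o))\ge v$, and let $\overline\cM$ be the class of their limits. In this section and the next, constants may depend on $n,N,A,v$. We work near $o$. This is no restriction, since the base point can be moved at the cost of changing $v$.

\subsection{A monotone quantity}
Let $M\in\cM$, $x\in B_3(o)$ and $t\in(0,1]$. Write $H=H(t,x,\cdot)=(4\pi t)^{-n/2}e^{-F}$. By Proposition \ref{prop:BG}, $\mu(B_{\sqrt t}(x))$ is comparable to $t^{n/2}$. So (R2) with $a=1$ gives
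\begin{equation}\label{eq:F}
|F|\le C\Big(1+\frac{\dist^2(x,\cdot)}t\Big),\qquad t|dF|^2H\le Ct^{-n/2}e^{-\dist^2(x,\cdot)/15t}.
\end{equation}
With $K=1$, set
\[
q=\Big|\nabla dF-\frac g{2t}\Big|^2+(\Ric_\phi+Kg)(dF,dF),
\]
which is a sum of two non-negative terms.

\begin{prop}\label{prop:W}
We have $\partial_tP_t\phi(x)\le n$. For a suitable constant $c$, the function
\[
\cW(x,t)=\int_M\big(t|dF|^2+F+3\phi\big)H\di\mu-ct
\]
is bounded by a constant, is locally absolutely continuous in $t$, and satisfies
\[
-\partial_t\cW(x,t)\ge1+\int_M\big(2tq+|d\phi|^2\big)H\di\mu .
\]
\end{prop}

\begin{proof}
The bound follows from \eqref{eq:F}. The chain rule and Bochner's formula give
\begin{gather}
(\partial_t+L)(FH)=\Big(|dF|^2-\frac n{2t}\Big)H,\label{eq:FH}\\
(\partial_t+L)(|dF|^2H)=-2\Gamma_2(F)H,\notag\\
H\operatorname{tr}\nabla dF=LH+|dF|^2H+\langle d\phi,dF\rangle H .\notag
\end{gather}
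Set $w=(t|dF|^2+F)H$. Expanding the square in $q$, we obtain
\[
(\partial_t+L)w=-2t(q-|dF|^2)H-2LH-2\langle d\phi,dF\rangle H .
\]
The last term has no sign, but $\langle d\phi,dF\rangle H=\partial_t(\phi H)-\dv_\mu(\phi\nabla H)$. This gives the first of the two identities
\begin{align*}
\partial_t(w+2\phi H)&=-2t(q-|dF|^2)H-L(w+2H)+2\dv_\mu(\phi\nabla H),\\
\partial_t(\phi H)&=-HL\phi+L(\phi H)+2\dv_\mu(\phi\nabla H),
\end{align*}
and the second follows from $\partial_tH=-LH$.

Multiply them by $\chi_R$ and integrate over $[t_1,t_2]\times M$. The functions $w$, $H$ and $|dH|$ are integrable and $\phi$ is bounded, so the terms containing derivatives of $\chi_R$ vanish as $R\to\infty$. The terms in $q\ge0$ and $L\phi+n\ge0$ converge by monotone convergence. Therefore
\begin{gather*}
\frac{\di}{\di t}\int(w+2\phi H)=-\int2tqH+2t\int|dF|^2H,\\
\frac{\di}{\di t}\int\phi H=-\int HL\phi\le n-\int|d\phi|^2H .
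\end{gather*}
Since $t\int|dF|^2H\le C$, adding these proves the result.
\end{proof}

To obtain a quantity which passes to the limit, we average in time. Set
\[
\cN(x,t)=\frac1t\int_0^t\cW(x,t')\di t',\qquad\Psi(x,t)=\frac1t\int_0^tP_{t'}\phi(x)\di t' .
\]
Both $\cN$ and $\Psi-nt/2$ are bounded and non-increasing in $t$. Integrating \eqref{eq:FH} gives
\begin{equation}\label{eq:N}
\cN(x,t)=\int_MFH\di\mu+\frac n2+3\Psi(x,t)-\frac{ct}2 .
\end{equation}
By (R2) and \eqref{eq:F}, the functions $\cN$ and $\Psi$ have local Lipschitz constants at most $C/\sqrt t$ in $x$ and $C/t$ in $t$. For each $X\in\overline\cM$, we fix an approximating sequence along which they converge locally uniformly on $B_3(o)\times(0,1]$. We keep the same names for the limits.

For $s^2\le\delta\le1/4$, define the \emph{entropy drop}
\[
e_\delta(x,s)=\cN(x,\delta s^2)-\cN(x,s^2/\delta).
\]
Since $\cN(x,t)=\int_0^1\cW(x,\lambda t)\di\lambda$ and $\cW$ is monotone, on a manifold we have
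\begin{equation}\label{eq:drop}
\begin{split}
2e_\delta(x,s)&\ge\cW(x,\delta s^2)-\cW(x,s^2/2\delta)\\
&\ge s^2+\int_{\delta s^2}^{s^2/2\delta}\!\!\int_M\big(2tq+|d\phi|^2\big)H\di\mu\di t .
\end{split}
\end{equation}
The double integral is invariant under rescaling, provided $K$ is rescaled in $q$.

\subsection{Rigidity}

\begin{prop}\label{prop:cone}
Let $M_\alpha\in\cM$, $y_\alpha\in B_3(o_\alpha)$ and $s_\alpha^2\le\delta_\alpha\to0$ satisfy $e_{\delta_\alpha}(y_\alpha,s_\alpha)\to0$. Assume that the rescalings by $s_\alpha$, based at $y_\alpha$, converge to $(Y,\dist,\mu,y)$. Then $Y$ is a Ricci cone with vertex $y$. On the rescaled spaces, $\phi_\alpha$ converges in $L^2_{loc}$ to a constant $\phi_\infty$, and the functions $F_\alpha$ based at $y_\alpha$ converge locally uniformly to
\[
\frac{\dist^2(y,\cdot)}{4t}+\log\vartheta-\phi_\infty,\qquad\text{where }\vartheta=\frac{\cH^n(B_1(y))}{\omega_n}\,.
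\]
\end{prop}

\begin{proof}
We work on the rescaled spaces. The limit is $\RCD(0,N)$ and Ahlfors $n$-regular.

\textbf{Step 1.} By \eqref{eq:drop} and the lower bound in (R2), $d\phi_\alpha\to0$ in $L^2_{loc}$. By the Poincar\'e inequality, $\phi_\alpha$ subconverges to a constant $\phi_\infty$. Theorem \ref{thm:vol} gives $\mu=e^{-\phi_\infty}\cH^n$, which also determines $\phi_\infty$.

\textbf{Step 2.} We show that $Y$ is $\RCD(0,n)$. By \cite{EKS}, it suffices to prove the weak Bochner inequality
\begin{equation}\label{eq:BE}
\int_Y\Big(\psi\langle dLu,du\rangle-\frac12|du|^2L\psi\Big)\di\mu\ge\frac1n\int_Y\psi(Lu)^2\di\mu .
\end{equation}
By density we may take $u=P_tu^0$ and $\psi=P_{t'}\psi^0$, where $t,t'>0$, $u^0,\psi^0\in\mathcal C_c(Y)$ and $\psi^0\ge0$. Approximate $u^0,\psi^0$ uniformly by functions on $M_\alpha$ with uniformly bounded supports, and let $u_\alpha$ and $\psi_\alpha\ge0$ be the corresponding heat flows. By Mosco convergence and the functional calculus, $u_\alpha$, $Lu_\alpha$, $\psi_\alpha$ and $L\psi_\alpha$ converge strongly in $W^{1,2}$. By (R2), $du_\alpha$, $\psi_\alpha$, $d\psi_\alpha$ and $L\psi_\alpha$ are uniformly bounded. Hence the left-hand side of \eqref{eq:BE} is the limit of the same expression on $M_\alpha$. After an integration by parts, justified by the cut-offs $\chi_R$, this limit equals $\lim\int\psi_\alpha Q(u_\alpha)\di\mu_\alpha$. Now
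\[
Q(u_\alpha)\ge|\nabla du_\alpha|^2\ge\tfrac1n\big(Lu_\alpha-\langle d\phi_\alpha,du_\alpha\rangle\big)^2 .
\]
By Step 1, the limit is at least $\frac1n\int_{B_R(y)}\psi(Lu)^2\di\mu$ for every $R$. This proves \eqref{eq:BE}.

\textbf{Step 3.} By \eqref{eq:drop}, along a subsequence and for a.e.\ $t>0$, we have $\nabla dF_\alpha-g_\alpha/2t\to0$ in $L^2_{loc}$. The forms $dF_\alpha$ are locally uniformly bounded, so $LF_\alpha\to-n/2t$ in $L^2_{loc}$ by Step 1. By (R3), $F_\alpha$ converges to the function $F$ of $Y$, and $L(4tF)=-2n$.

As $t\to0$, (R2) with $a$ arbitrarily small shows that $4tF\to\dist_y^2$ locally uniformly, where $\dist_y=\dist(y,\cdot)$. By Caccioppoli's inequality, $L\dist_y^2=-2n$ in the weak sense. Testing against $\chi(\dist_y/r)$, with $\chi\in\mathcal C^1_c([0,\infty))$, shows that $r^{-n}\int\chi(\dist_y/r)\di\mu$ has zero derivative in $r$. So $\mu(B_r(y))/r^n$ is constant. We conclude by (R6) and \eqref{eq:coneH}.
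\end{proof}

\begin{theorem}\label{thm:cone}
Every $X\in\overline\cM$ satisfies \emph{(ii)} and \emph{(iii)} of Theorem \ref{thm:A}.
\end{theorem}

\begin{proof}
Let $x\in B_1(o)$. The limits $\cN(x,0^+)$ and $\Psi(x,0^+)$ exist, so $e_\delta(x,s)\to0$ as $s\to0$ for each $\delta$. By a diagonal argument, every tangent cone at $x$ arises as in Proposition \ref{prop:cone}. This proves (ii).

We can also arrange that the values of $\cN$ and $\Psi$ at $(y_\alpha,s_\alpha^2)$ tend to $\cN(x,0^+)$ and $\Psi(x,0^+)$. The Gaussian bounds allow us to pass to the limit in the definition of $\Psi$ and in \eqref{eq:N}. We get
\[
\Psi(x,0^+)=\phi_\infty,\qquad\cN(x,0^+)=n+\log\vartheta+2\phi_\infty .
\]
So $\vartheta$ is the same for all tangent cones at $x$. If $x\notin\cS^{n-2}$, one of them splits off $\R^{n-1}$, hence is $\R^n$ or a half-space. By Lemma \ref{lem:degree} it is $\R^n$. Thus $\vartheta=1$, and all tangent cones at $x$ are Euclidean by (R7).
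\end{proof}

\section{Stratification}\label{s:strat}

In this section we prove the following.

\begin{theorem}\label{thm:strat}
Every $X\in\overline\cM$ satisfies \emph{(iv)} of Theorem \ref{thm:A}, with a constant $C(n,N,A,v,\eps,R)$.
\end{theorem}

Fix $0\le k\le n-2$ and $\eps>0$. Constants may now depend on $\eps$ too. Set
\[
\tau=2^{-8n-2},\qquad\xi=(\tau/4)^2 .
\]
A finite subset of a ball $B_s(x)$ is \emph{thick} if it has at least $\xi^{1/2-k}$ points, at mutual distances greater than $\xi s$. For $k\ge1$, a closed unit ball of $\R^{k-1}$ contains at most $(3/\xi)^{k-1}<\xi^{1/2-k}$ points at mutual distances at least $\xi$. Hence, if a limit of thick subsets of unit balls lies in a Euclidean space, its affine span has dimension at least $k$. Define
\[
\beta_\delta(x,s)=\inf\Big\{\max_{y\in\Lambda}e_\delta(y,s):\ \Lambda\subset B_s(x)\text{ thick}\Big\}\in(0,+\infty].
\]
We say that $(x,s)$ is \emph{$\delta$-good} if $x\in B_2(o)\cap\cS^k_\eps(\delta s,s)$, $s^2\le\delta$ and $\beta_\delta(x,s)<\delta$.

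\subsection{Hessian estimates}
On a manifold, once a center $x$ is given, we write
\[
\En_s(u)=\fint_{B_s(x)}|du|^2\di\mu,\qquad\He_s(u)=s^2\fint_{B_s(x)}Q(u)\di\mu .
\]
Both are squares of seminorms.

\begin{lemma}\label{lem:split}
Let $(x_\alpha,s_\alpha)$ be $\delta_\alpha$-good in $M_\alpha\in\cM$, with $\delta_\alpha\to0$, and set $\beta_\alpha=\beta_{\delta_\alpha}(x_\alpha,s_\alpha)$. After rescaling by $s_\alpha$ and passing to a subsequence, the following holds.
\begin{enumerate}[(a)]
\item $(M_\alpha,x_\alpha)$ converges to a Ricci cone $(Y,x)$ with spine $\R^k$. The spine contains $\cS^k_\eps(0,1)$, which contains $x$. In particular Lemma \ref{lem:gap} applies at $x$, with an $\eta$ independent of the sequence.
\item There are smooth, uniformly Lipschitz functions $z_{1,\alpha},\dots,z_{k,\alpha}$ on $B_2(x_\alpha)$, converging strongly in $W^{1,2}$ to $z_1,\dots,z_k$, such that $\He_1(z_{a,\alpha})=O(\beta_\alpha)$.
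\end{enumerate}
\end{lemma}

\begin{proof}
Choose thick sets on which the entropy drop is at most $2\beta_\alpha$. By Proposition \ref{prop:cone}, the limit $Y$ is a Ricci cone and these sets converge to sets of vertices. So we can select points $y_{0,\alpha},\dots,y_{k,\alpha}$ in them which converge to affinely independent vertices $y_0,\dots,y_k$.

Symmetry of a ball is an open condition, so $x\in\cS^k_\eps(0,1)$. No tangent cone at a point of this set splits off $\R^{k+1}$. Therefore the spine has dimension exactly $k$ and contains this set. This proves (a).

By \eqref{eq:drop} and (R2), for each $l$ there is a time $t\in[1,2]$ at which the function $b_{l,\alpha}=2tF$, based at $y_{l,\alpha}$, satisfies
\[
\int_{B_3(x_\alpha)}\Big(|\nabla db_{l,\alpha}-g|^2+(\Ric_\phi+Kg)(db_{l,\alpha},db_{l,\alpha})\Big)\di\mu\le C\beta_\alpha .
\]
The tensor $\Ric_\phi+Kg$ is non-negative, so $\int_{B_3(x_\alpha)}Q(b_{l,\alpha}-b_{0,\alpha})\di\mu\le C\beta_\alpha$. These differences are locally uniformly Lipschitz. By Proposition \ref{prop:cone}, they converge to $\frac12(\dist^2_{y_l}-\dist^2_{y_0})$, and by \eqref{eq:Q} and (R3) the convergence is strong in $W^{1,2}(B_2)$. The limits are affine functions of $z$ with linearly independent gradients $y_0-y_l$. Fixed affine combinations of the differences give (b).
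\end{proof}

\begin{lemma}\label{lem:decay}
There are constants $\theta=2^{-m}$, $\delta_0>0$ and $C$ with the following property. If $\delta\le\delta_0$, if $(x,s)$ is $\delta$-good in $M\in\cM$, and if $u$ is harmonic on $B_{2s}(x)$, then
\[
\He_{\theta s}(u)\le\tfrac12\He_s(u)+C\beta_\delta(x,s)\,\En_s(u).
\]
\end{lemma}

\begin{proof}
Fix $\theta\le1/4$ and suppose that no $\delta_0,C$ work. After rescaling, we obtain a sequence as in Lemma \ref{lem:split} and harmonic functions $u_\alpha$, normalized so that
\[
\He_\theta(u_\alpha)=1,\qquad\He_1(u_\alpha)\le2,\qquad\beta_\alpha\En_1(u_\alpha)\to0 .
\]
Let $\ell_\alpha$ be the $\En_1$-orthogonal projection of $u_\alpha$ on the span of the $z_{a,\alpha}$. Its coefficients are $O(\En_1(u_\alpha)^{1/2})$, so $\He_1(\ell_\alpha)\to0$. Using \eqref{eq:Q}, we see that $w_\alpha=u_\alpha-\ell_\alpha$ satisfies
\[
\He_\theta(w_\alpha)\to1,\qquad\He_1(w_\alpha)\le2+o(1),\qquad\|Lw_\alpha\|_{L^2(B_1)}\to0 .
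\]

Set $a_\alpha=\max\{1,\En_1(w_\alpha)^{1/2}\}$. After subtracting its mean, $w_\alpha/a_\alpha$ converges, strongly in $W^{1,2}$ on smaller balls, to a harmonic function $w$ on $B_1(x)$ with $\En_1(w)\le1$. The $z_{a,\alpha}$ are uniformly Lipschitz and thin annuli have small measure, so orthogonality passes to the limit: $\int_{B_1(x)}\langle dw,dz_a\rangle\di\mu=0$. Lemma \ref{lem:gap} then gives, for each $r<1$,
\begin{equation}\label{eq:dec}
\En_r(w_\alpha)\le(r^{2\eta}+o(1))\,a_\alpha^2 .
\end{equation}
The Poincar\'e inequality applied to $|dw_\alpha|$ yields
\[
\En_1(w_\alpha)^{1/2}\le\En_{1/2}(w_\alpha)^{1/2}+C\He_1(w_\alpha)^{1/2}.
\]
Thus $a_\alpha\le(2^{-\eta}+o(1))a_\alpha+C$. So $\limsup a_\alpha\le C$, with $C$ independent of $\theta$ and of the sequence.

Finally, integrate Bochner's formula for $w_\alpha$ against the square of a cut-off function from (R1). This gives
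\[
\He_\theta(w_\alpha)\le C\En_{2\theta}(w_\alpha)+C\theta^2\fint_{B_{2\theta}}(Lw_\alpha)^2\di\mu .
\]
With \eqref{eq:dec}, we get $1\le C\theta^{2\eta}$ in the limit. This is false if $\theta$ was chosen small enough.
\end{proof}

\begin{lemma}\label{lem:nondeg}
Let $M\in\cM$, $x\in B_2(o)$, $R\le1$ and $s_j=2^{-j}R$. Let $u$ be harmonic on $B_{2R}(x)$, with $|du|\le C_0$. Set $\Theta=|du|^2-1$ and $\omega=R^2+\fint_{B_{2R}(x)}|\Theta|\di\mu$. Then, with $C$ depending also on $C_0$, we have $\He_R(u)\le C\omega$ and, for all $J\ge0$,
\[
\fint_{B_{s_J}(x)}|\Theta|\di\mu\le C\Big(\omega+\sum_{j\le J}\He_{s_j}(u)\Big).
\]
\end{lemma}

\begin{proof}
We have $-L\Theta=2Q(u)-2|du|^2$. Testing against a cut-off function gives the first claim.

For the second we may assume $J\ge1$. Let $\chi$ be the cut-off function of (R1) for $B_R(x)$. For $y\in B_{R/4}(x)$ and $H=H(t,y,\cdot)$,
\[
\partial_tP_t(\chi\Theta)(y)=-\int\chi HL\Theta\di\mu+\int\Theta\big(HL\chi-2\langle d\chi,dH\rangle\big)\di\mu .
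\]
By (R2), the last integral is $O(\omega/R^2)$ for $t\le R^2$, and $P_{R^2}(\chi\Theta)(y)=O(\omega)$. Hence, for $0\le t\le R^2$,
\begin{equation}\label{eq:rep}
\Big|P_t(\chi\Theta)(y)+2\int_t^{R^2}P_{t'}(\chi Q(u))(y)\di t'\Big|\le C\omega .
\end{equation}
Taking $t=0$ shows that $\Theta\le C\omega$ on $B_{R/4}(x)$. Outside this ball, $H(t,x,\cdot)\le CR^{-n}$. So $P_t(\chi\Theta_+)(x)\le C\omega$ for all $t\le R^2$.

For $t'\in[s_{i+1}^2,s_i^2]$, we have $H(t',x,\cdot)\chi\le Cs_i^{-n}\sum_{j\le i}e^{-4^{i-j}/20}\mathbf 1_{B_{s_j}(x)}$. Integrating and summing over $i<J$ gives
\[
\int_{s_J^2}^{R^2}P_{t'}(\chi Q(u))(x)\di t'\le C\sum_{j\le J}\He_{s_j}(u).
\]
Since $|\Theta|=2\Theta_+-\Theta$, inequality \eqref{eq:rep} now bounds $P_{s_J^2}(\chi|\Theta|)(x)$ by the desired quantity. We conclude with the lower bound in (R2).
\end{proof}

\subsection{Bi-Lipschitz maps}
From now on, $s_j=2^{-j}R$ whenever a radius $R$ is given.

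\begin{prop}\label{prop:bilip}
There is a constant $\delta\in(0,\xi]$ with the following property. Let $X\in\overline\cM$, let $R^2\le\delta$, and let $G\subset B_2(o)$ have diameter at most $R/8$. Suppose that each $x\in G$ has a radius $\rho_x\in[0,R)$ such that
\[
x\in\cS^k_\eps(\delta\rho_x,R),\qquad\sum_{s_j>\rho_x}\beta_\delta(x,s_j)<\delta .
\]
Then there is $u:G\to\R^k$, with $|u|\le R$, such that
\begin{equation}\label{eq:bilip}
\tfrac12\dist(x,y)\le|u(x)-u(y)|\le2\dist(x,y)
\end{equation}
whenever $\dist(x,y)\ge\max\{\rho_x,\rho_y\}$.
\end{prop}

\begin{proof}
\textbf{Step 1.} We first treat manifolds, for all small $\delta$. Here we assume only that $\diam G<R/4$, and we prove \eqref{eq:bilip} whenever $\dist(x,y)\ge\frac12\max\{\rho_x,\rho_y\}$.

Suppose that there are counterexamples with $\delta_\alpha\to0$. Pick $p_\alpha\in G_\alpha$. The pair $(p_\alpha,R_\alpha)$ is $\delta_\alpha$-good. By Lemma \ref{lem:split}(a) and (R3), we can approximate the coordinates $z_a$ of the limit cone by harmonic functions. Scaling back, we obtain harmonic maps $u_\alpha:B_{3R_\alpha}(p_\alpha)\to\R^k$ with $|du_\alpha|\le C$, with $|u_\alpha|\le R_\alpha$ on $G_\alpha$, and with
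\[
\fint_{B_{3R_\alpha}(p_\alpha)}|\Gr(u_\alpha)-\Id|\di\mu\to0 .
\]
Take any center $x\in G_\alpha$, and let $w$ be the component of $u_\alpha$ along a unit vector. The number $\omega$ of Lemma \ref{lem:nondeg} tends to $0$ uniformly in these choices. We have $\He_{s_j}(w)\le C\omega$ for $j<m$. For $s_j>\rho_x$, the pair $(x,s_j)$ is $\delta_\alpha$-good, so Lemma \ref{lem:decay} gives
\[
\He_{s_{j+m}}(w)\le\tfrac12\He_{s_j}(w)+C\beta_{\delta_\alpha}(x,s_j).
\]
Summing, we get $\sum_{s_j>\rho_x}\He_{s_j}(w)\le C(\omega+\delta_\alpha)$. By Lemma \ref{lem:nondeg} and polarization,
\begin{equation}\label{eq:allscales}
\sup_{x\in G_\alpha}\ \sup_{s_j>\rho_x}\ \fint_{B_{s_j}(x)}|\Gr(u_\alpha)-\Id|\di\mu\to0 .
\end{equation}

Let $x_\alpha\ne y_\alpha$ be a pair for which $u_\alpha$ violates our claim. Choose $j$ with $s_j/8\le\dist(x_\alpha,y_\alpha)<s_j/4$. Then $s_j>\max\{\rho_{x_\alpha},\rho_{y_\alpha}\}$. Rescale by $s_j$ and apply Lemma \ref{lem:split}(a) again. The points converge to distinct points $x,y$ of $\cS^k_\eps(0,1)$, hence of the spine. By \eqref{eq:allscales}, the rescaled maps $u_\alpha-u_\alpha(x_\alpha)$ converge to a harmonic map $u$ on $B_1(x)$ with $\Gr(u)=\Id$. Since $\En_r(u_a)$ does not depend on $r$, Lemma \ref{lem:gap} shows that $u$ is an affine function of $z$. So $u$ is an isometry on the spine, and $|u(x)-u(y)|=\dist(x,y)$. This is a contradiction.

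\textbf{Step 2.} Take the $\delta$ given by Step 1 for $\eps/2$, and let $X\in\overline\cM$. By Tychonoff's theorem it suffices to treat finite sets $G$. We may then assume that all $\rho_x$ are positive. Lift $G$ to the approximating manifolds, keeping the radii. For large $\alpha$, the lift of $x$ belongs to $\cS^k_{\eps/2}(\delta\rho_x,R)$. Thick sets lift to thick sets and $\cN$ converges, so the finite sums of the $\beta_\delta$ remain less than $\delta$. Apply Step 1 and pass to the limit.
\end{proof}

\subsection{A stopping time argument}
We fix the constant $\delta$ of Proposition \ref{prop:bilip}.

\begin{prop}\label{prop:stop}
There is a constant $\zeta>0$ with the following property. Let $X\in\overline\cM$ and $0\le r<R\le\sqrt\delta$. Let $\sigma$ be a finite Borel measure whose support lies in $B_2(o)\cap\cS^k_\eps(\delta r,R)$ and has diameter at most $R/8$. Set
\[
Z_j=\{y\in\supp\sigma:\ \cN(y,\delta s_j^2)-\cN(y,R^2/\delta)>\zeta\},
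\]
and assume that
\begin{enumerate}[(a)]
\item $\sigma(X)\ge2^{-6n}R^k$;
\item $\sigma(\bar B_s(p))\le s^k$ for all $p\in X$ and $s>\delta r$;
\item $\sigma(Z_j\cap B_{s_j}(p))\le\tau s_j^k/2$ for all $p\in X$ and $s_j>r$.
\end{enumerate}
Then there is a Borel set $G\subset\supp\sigma$, with $\sigma(G)>0$, such that $\sigma(B_{s_j}(x))\ge\tau s_j^k$ for all $x\in G$ and $s_j>r$. If $r=0$, then $G$ is bi-Lipschitz equivalent to a subset of $\R^k$.
\end{prop}

\begin{proof}
Call $x\in\supp\sigma$ \emph{stopped} if $\sigma(B_{s_j}(x))<\tau s_j^k$ for some $s_j>r$, and let $\rho_x$ be the largest such $s_j$. By (a), $\rho_x\le R/2$. For the other points set $\rho_x=r$. Define
\[
a_j(x)=s_j^{-k}\int_{B_{s_j}(x)\setminus Z_j}e_\delta(y,s_j)\di\sigma(y).
\]

If $s_j>\rho_x$, then $\sigma(B_{s_j}(x)\setminus Z_j)\ge\tau s_j^k/2$ by (c). By Chebyshev's inequality, $e_\delta(\cdot,s_j)\le4a_j(x)/\tau$ on a subset of $B_{s_j}(x)$ of measure at least $\tau s_j^k/4$. In this subset take a maximal family of points at mutual distances greater than $\xi s_j$. By (b) it has at least $\tau\xi^{-k}/4=\xi^{1/2-k}$ points, so it is thick. Hence
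\[
\beta_\delta(x,s_j)\le4a_j(x)/\tau\qquad\text{whenever }s_j>\rho_x .
\]

The intervals $[\delta s_j^2,s_j^2/\delta]$ have bounded overlap and $\cN$ is monotone. So for each $y$, the sum of $e_\delta(y,s_j)$ over those $j$ with $y\notin Z_j$ is at most $C\zeta$. By Fubini's theorem and (b),
\[
\int\sum_{s_j>r}a_j\di\sigma\le\sum_{s_j>r}\int_{X\setminus Z_j}e_\delta(y,s_j)\di\sigma(y)\le C\zeta\,\sigma(X).
\]
For $\zeta$ small, the set $G_0=\{x\in\supp\sigma:\sum_{s_j>r}a_j(x)<\tau\delta/4\}$ therefore has measure at least $\sigma(X)/2$. Proposition \ref{prop:bilip} applies to $G_0$ and gives a map $u$.

Select stopped points $x_i\in G_0$ by decreasing radius, each outside the balls $B_{\rho_{x_l}}(x_l)$ already selected, exhausting each radius before passing to the next. The selected balls cover the stopped points of $G_0$, and $\dist(x_i,x_l)\ge\max\{\rho_{x_i},\rho_{x_l}\}$ for $i\ne l$. By \eqref{eq:bilip}, the Euclidean balls of centers $u(x_i)$ and radii $\rho_{x_i}/4$ are disjoint and lie in a ball of radius $R$. Thus $\sum_i\rho_{x_i}^k\le4^kR^k$. The stopped points of $G_0$ then have measure at most
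\[
\tau\sum_i\rho_{x_i}^k\le\tau4^kR^k\le\sigma(X)/4 .
\]
The remaining points of $G_0$ form the required set $G$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:strat}}
Denote by $R_0$ the radius $R$ in (iv). Decreasing it enlarges the stratum, so we may assume that $R_0\le\sqrt\delta$. The volume estimate is trivial unless $r\le R_0/16$.

\smallskip
\textbf{Step 1: the volume estimate.} Let $\Lambda$ be a maximal $r$-separated subset of $\cS^k_\eps(r,R_0)\cap B_1(o)$. For $b\in\R$, set
\begin{gather*}
\Lambda(b,p,s)=\{y\in\Lambda\cap\bar B_s(p):\ \cN(y,(16s)^2/\delta)\ge b\},\\
\cA(b)=\sup\big\{(r/s)^k\,\#\Lambda(b,p,s):\ p\in X,\ r\le s\le R_0/16\big\}.
\end{gather*}
We claim that
\begin{equation}\label{eq:rec}
\cA(b)\le C\big(1+\cA(b+\zeta)\big).
\end{equation}

Assume that $\cA(b)>0$, and choose $(p,s)$ achieving at least half of the supremum. Set $R=16s$ and $r'=16r/\delta$. If $R\le r'$, then $\#\Lambda(b,p,s)\le C$ by doubling, and \eqref{eq:rec} holds.

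Otherwise, let $\sigma$ give mass $r^k/\cA(b)$ to each point of $\Lambda(b,p,s)$. We check the assumptions of Proposition \ref{prop:stop}, with $r'$ in place of $r$. We have $s^k/2\le\sigma(X)\le s^k$. This gives (a), and it gives (b) for radii at least $s$. For $r\le s'\le s$, monotonicity of $\cN$ implies $\supp\sigma\cap\bar B_{s'}(p')\subset\Lambda(b,p',s')$, which gives the rest of (b).

If $s_j>r'$, put $s'=\delta s_j/16\in(r,s]$. Then $(16s')^2/\delta=\delta s_j^2$, so $Z_j\cap\bar B_{s'}(p')\subset\Lambda(b+\zeta,p',s')$ for all $p'$. Covering a ball of radius $s_j$ by boundedly many balls of radius $s'$, we get
\[
\sigma(Z_j\cap B_{s_j}(p'))\le C\,\frac{\cA(b+\zeta)}{\cA(b)}\,s_j^k .
\]
So either \eqref{eq:rec} holds or (c) holds. In the latter case, Proposition \ref{prop:stop} gives a point $x$ such that, for the radius $s_j\in(r',2r']$,
\[
\tau s_j^k\le\sigma(B_{s_j}(x))\le Cr^k/\cA(b).
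\]
Then $\cA(b)\le C$, and \eqref{eq:rec} is proved.

Since $|\cN|\le C_1$ for some constant $C_1$, we have $\cA(b)=0$ for $b>C_1$. A bounded number of applications of \eqref{eq:rec} gives $\cA(-C_1)\le C$. Hence $\#\Lambda\le C(R_0)r^{-k}$. The balls $B_{2r}(y)$, $y\in\Lambda$, have measure at most $Cr^n$ and cover the neighborhood in (iv). The volume estimate follows. Letting $r\to0$, we also get
\begin{equation}\label{eq:finite}
\cH^k\big(\cS^k_\eps(0,R_0)\cap B_1(o)\big)<\infty .
\end{equation}

\smallskip
\textbf{Step 2: rectifiability.} Let $E$ be a Borel subset of the set in \eqref{eq:finite}, with $\cH^k(E)>0$. A set of finite $\cH^k$-measure has upper density between $2^{-k}$ and $1$ at almost all of its points \cite[2.10.19]{Fed}. By Egorov's theorem, there is a compact set $E'\subset E$ of positive measure on which $\cN(\cdot,t)$ converges uniformly as $t\to0$, and such that $\cH^k(E'\cap\bar B_s(x))\le2\omega_ks^k$ for all $x\in E'$ and all $s$ below a fixed radius. There are $p\in E'$ and arbitrarily small $R$ with
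\[
\cH^k(E'\cap\bar B_{R/16}(p))\ge2^{-k-1}\omega_k(R/16)^k .
\]
Let $\sigma$ be the restriction of $(2^{k+1}\omega_k)^{-1}\cH^k$ to $E'\cap\bar B_{R/16}(p)$. For small $R$, assumptions (a) and (b) of Proposition \ref{prop:stop} hold with $r=0$, and all the $Z_j$ are empty. We obtain a set $G\subset E$ of positive measure which is bi-Lipschitz equivalent to a subset of $\R^k$.

Let $x\in G$. Since $\sigma(B_{s_j}(x))\ge\tau s_j^k$, the set $E'$ contains a thick subset of every $B_{s_j}(x)$. By Proposition \ref{prop:cone} and the uniform convergence of $\cN$ on $E'$, limits of points of $E'$ in a tangent cone at $x$ are vertices. So every tangent cone at $x$ splits off $\R^k$.

By exhaustion, countably many such sets $G$ cover almost all of the set in \eqref{eq:finite}. It remains to note that $\cS^k\subset\bigcup_i\cS^k_{1/i}(0,1/i)$. Indeed, a point outside this union has a tangent cone whose unit ball is a limit of unit balls of cones $\R^{k+1}\times C(Z_i)$. Being itself a cone, this tangent cone splits off $\R^{k+1}$. \qed

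\section{Dynkin limits and Kato limits}\label{s:end}

\subsection{Proof of Theorem \ref{thm:C}(a)}
Increase $\gamma$ slightly and apply Proposition \ref{prop:time} with $\kappa=\gamma$. By the Arzel\`a--Ascoli theorem, the distances of $\bar g_\alpha=e^{2h_\alpha}g_\alpha$ subconverge to a distance $\bar\dist$ on $X$, with $\dist\le\bar\dist\le e^C\dist$. After a fixed rescaling, the weighted manifolds are admissible. Under \eqref{NC} they belong to a class $\cM$. Theorems \ref{thm:vol}, \ref{thm:cone} and \ref{thm:strat} give the result. \qed

\subsection{Proof of Theorem \ref{thm:A}}
Choose $T$ with $f(T)<1/n$ and apply the previous construction. It is enough to argue along a subsequence. By Proposition \ref{prop:time}, the $h_\alpha$ are now uniformly equicontinuous, so we may assume that they converge to a function $h$. For either metric, minimizing geodesics between points of $B_r(x_\alpha)$ stay in $B_{Cr}(x_\alpha)$. Hence, for each $\eps>0$ there is $r_0(n,f,\eps)>0$ such that, for all $x\in X$,
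\[
e^{h(x)-\eps}\dist\le\bar\dist\le e^{h(x)+\eps}\dist\qquad\text{on }B_{r_0}(x).
\]
This has three consequences.

First, $\cH^n_{\bar\dist}=e^{nh}\cH^n_\dist$, so $\nu_{g_\alpha}=e^{-nh_\alpha}\nu_{\bar g_\alpha}$ converges weakly to $\cH^n_\dist$. This measure is zero or locally doubling, so spheres are negligible and (i) follows.

Second, $\dist$ and $\bar\dist$ have the same tangent cones, hence the same strata $\cS^k$. This gives (ii), (iii) and the first part of (iv).

Third, the set $\cS^k_\eps(r,R)$ of $\dist$ is contained in the set $\cS^k_{\eps/2}(Cr,R')$ of $\bar\dist$, for some $R'=R'(n,f,\eps,R)>0$. This gives the estimate in (iv). It also shows that $\cS^{n-2}_\eps(0,\eps)$ is $(n-2)$-rectifiable, with locally finite measure.

To prove (v), fix a bounded open set $\Omega\subset X$. Let $(Y,y)$ be a limit of $(X,s_i^{-1}\dist,x_i)$, where $x_i\in\Omega$ and $s_i\to0$. It is a limit of manifolds with $\Kato_1\to0$, which are non-collapsing by Theorem \ref{thm:B}. Apply Proposition \ref{prop:time} to them with $\kappa\to0$, so that $K\to0$, $A\to0$ and $N\to n$. With Theorem \ref{thm:vol}, we see that $(Y,\cH^n)$ is $\RCD(0,n)$ and that the measures of balls converge. By Theorem \ref{thm:cone}, if $B_1(y)$ is the unit ball of a cone $\R^{n-1}\times C(Z)$, then this cone is $\R^n$.

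By compactness and (R7), for each $\eta>0$ there is thus $\eps>0$ such that, for $x\in\Omega$ and $s\le\eps$:
\begin{enumerate}[(1)]
\item if $B_s(x)$ is $(n-1,\eps)$-symmetric, then $\cH^n(B_s(x))\ge(1-\eta)\omega_ns^n$;
\item if $\cH^n(B_s(x))\ge(1-\eps)\omega_ns^n$, then $B_{s/2}(x)$ is $\eta s$-close to $\mathbb B_{s/2}$.
\end{enumerate}
Let $x\in\Omega\setminus\cS^{n-2}_\eps(0,\eps)$, and let $s$ be as in (1). By Theorem \ref{thm:B} and (i), for all $x'\in B_{\eta s}(x)$ and $r\le s$,
\[
\cH^n(B_r(x'))\ge e^{-Cf(4s^2)}(1+\eta)^{-n}(1-\eta)\,\omega_nr^n .
\]
If $\eta$ and then $\eps$ are small enough, (2) shows that all small balls near $x$ are as close to Euclidean balls as the Reifenberg theorem \cite[Appendix 1]{CC} requires. So $x$ has a bi-H\"older chart. The set of points without such a chart is closed, and its intersection with $\Omega$ lies in $\cS^{n-2}_\eps(0,\eps)$. This proves (v). \qed

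\subsection{Proof of Theorem \ref{thm:C}(b)}
We create shortcuts along thin tubes; compare with the Finsler limits of conformal metrics in \cite[Theorem 7.1]{ACT}. On the flat torus $(\R^n/\mathbb Z^n,g_0)$, write $x=(x_1,x')$. Fix $a\in(0,1]$ and a smooth function $\chi:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and supported in $[0,1)$. For integers $\alpha\ge2$, set $\rho=\alpha^{-n}$ and
\[
g_\alpha=e^{-2u_\alpha}g_0,\qquad u_\alpha(x)=a\,\chi\big(\rho^{-1}\operatorname{dist}(x',\alpha^{-1}\mathbb Z^{n-1})\big).
\]
The total volumes tend to $1$.

Let $U$ be the $\rho$-neighborhood of $\alpha^{-1}\mathbb Z^{n-1}$ in $\R^{n-1}/\mathbb Z^{n-1}$. Then $\Ric_-\le C(n)a\rho^{-2}\mathbf 1_U(x')$. The metrics are uniformly equivalent to $g_0$, so their heat kernels satisfy uniform Gaussian upper bounds \cite{SC}. Thus $\int_0^1H(t,x,y)\di t\le C(n)|x-y|^{2-n}$, where $|x-y|$ is the flat distance. Integrating first in $y_1$ and using $n\ge4$, we find
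\[
\Kato_1(g_\alpha)\le\frac{Ca}{\rho^2}\sup_{x'}\int_U|x'-y'|^{3-n}\di y'\le\frac{Ca}{\rho^2}\big(\rho^2+(\alpha\rho)^{n-1}\big)\le C(n)a .
\]
This is at most $\gamma$ if $a$ is small.

We claim that, on the universal cover, the distances converge to the one given by the norm
\[
\|x\|=\min_{t\in\R}\big(e^{-a}|t|+|x-te_1|\big).
\]
For the upper bound, follow the axis of a nearby tube and then a straight segment. For the lower bound, let $p$ belong to the dual unit ball, that is, $|p|\le1$ and $|p_1|\le e^{-a}$. There is a $(1+o(1))$-Lipschitz map $\Pi_\alpha$ of $\R^{n-1}$ which collapses the ball of radius $\rho$ around each lattice point to its center. It acts radially in the balls of radius $1/(2\alpha)$ around these points, and is the identity elsewhere. The function $p_1x_1+p'\cdot\Pi_\alpha(x')$ is $(1+o(1))$-Lipschitz for $g_\alpha$, and it converges uniformly to $p\cdot x$. This proves the claim.

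The unit ball $\mathcal B$ of the norm is the convex hull of the Euclidean unit ball and of $\pm e^ae_1$. It is not an ellipsoid, so all tangent cones of the limit torus are non-Euclidean normed spaces. The total $\cH^n$-measure of the limit is $\omega_n/|\mathcal B|<1$ (see \cite{Kir}), so volume convergence fails. \qed

\begin{thebibliography}{CMT4}

\bibitem[ABS]{ABS} G.~Antonelli, E.~Bru\`e, D.~Semola, \emph{Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces}, Anal. Geom. Metr. Spaces 7 (2019).

\bibitem[ACT]{ACT} C.~Aldana, G.~Carron, S.~Tapie, \emph{$A_\infty$ weights and compactness of conformal metrics under $L^{n/2}$ curvature bounds}, Anal. PDE 14 (2021).

\bibitem[AH1]{AH1} L.~Ambrosio, S.~Honda, \emph{New stability results for sequences of metric measure spaces with uniform Ricci bounds from below}, in Measure theory in non-smooth spaces, De Gruyter, 2017.

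\bibitem[AH2]{AH2} L.~Ambrosio, S.~Honda, \emph{Local spectral convergence in $\RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).

\bibitem[AHT]{AHT} L.~Ambrosio, S.~Honda, D.~Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on $\RCD^*(K,N)$ spaces}, Ann. Global Anal. Geom. 53 (2018).

\bibitem[BRRT]{BRRT} M.~Braun, C.~Rigoni, C.~Rose, D.~Tewodrose, \emph{Doubling, Poincar\'e and Gromov--Hausdorff precompactness for tamed spaces}, arXiv:2610.11478.

\bibitem[CC]{CC} J.~Cheeger, T.~Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem[Che]{Che} J.~Cheeger, \emph{Degeneration of Riemannian metrics under Ricci curvature bounds}, Lezioni Fermiane, Pisa, 2001.

\bibitem[CJN]{CJN} J.~Cheeger, W.~Jiang, A.~Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).

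\bibitem[CMT1]{CMT1} G.~Carron, I.~Mondello, D.~Tewodrose, \emph{Limits of manifolds with a Kato bound on the Ricci curvature}, Geom. Topol. 28 (2024); arXiv:2102.05940.

\bibitem[CMT2]{CMT2} G.~Carron, I.~Mondello, D.~Tewodrose, \emph{Limits of manifolds with a Kato bound on the Ricci curvature. II}, arXiv:2205.01956.

\bibitem[CMT3]{CMT3} G.~Carron, I.~Mondello, D.~Tewodrose, \emph{Kato meets Bakry--\'Emery}, arXiv:2305.07428.

\bibitem[CMT4]{CMT4} G.~Carron, I.~Mondello, D.~Tewodrose, \emph{Strong Kato limit can be branching}, arXiv:2411.18097.

\bibitem[Col]{Col} T.~Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).

\bibitem[DPG1]{DPG1} G.~De Philippis, N.~Gigli, \emph{From volume cone to metric cone in the nonsmooth setting}, Geom. Funct. Anal. 26 (2016).

\bibitem[DPG2]{DPG2} G.~De Philippis, N.~Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).

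\bibitem[DS]{DS} G.~David, S.~Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$}, Ast\'erisque 193 (1991).

\bibitem[EKS]{EKS} M.~Erbar, K.~Kuwada, K.-T.~Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).

\bibitem[Fed]{Fed} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[GMS]{GMS} N.~Gigli, A.~Mondino, G.~Savar\'e, \emph{Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows}, Proc. Lond. Math. Soc. 111 (2015).

\bibitem[Hua]{Hua} X.-T.~Huang, \emph{On the asymptotic behavior of the dimension of spaces of harmonic functions with polynomial growth}, J. Reine Angew. Math. 762 (2020).

\bibitem[JLZ]{JLZ} R.~Jiang, H.~Li, H.~Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).

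\bibitem[Ket]{Ket} C.~Ketterer, \emph{Obata's rigidity theorem for metric measure spaces}, Anal. Geom. Metr. Spaces 3 (2015).

\bibitem[Kir]{Kir} B.~Kirchheim, \emph{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994).

\bibitem[Li]{Li} X.-D.~Li, \emph{Perelman's entropy formula for the Witten Laplacian on Riemannian manifolds via Bakry--Emery Ricci curvature}, Math. Ann. 353 (2012).

\bibitem[MN]{MN} A.~Mondino, A.~Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).

\bibitem[MP]{MP} A.~Mondino, R.~Perales, \emph{Gromov--Hausdorff and intrinsic flat convergence of $\RCD(K,N)$ and Kato spaces}, arXiv:2602.03280.

\bibitem[Ni]{Ni} L.~Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. 14 (2004).

\bibitem[NV]{NV} A.~Naber, D.~Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).

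\bibitem[SC]{SC} L.~Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge Univ. Press, 2002.

\bibitem[Wu]{Wu} Y.~Wu, \emph{Relative volume comparison theorem under Kato type conditions}, arXiv:2609.30156.

\bibitem[WW]{WW} G.~Wei, W.~Wylie, \emph{Comparison geometry for the Bakry--Emery Ricci tensor}, J. Differential Geom. 83 (2009).

\bibitem[WZ]{WZ} F.~Wang, X.~Zhu, \emph{Structure of spaces with Bakry--\'Emery Ricci curvature bounded below}, arXiv:1304.4490.

\bibitem[Yan]{Yang} N.~Yang, \emph{A note on nonnegative Bakry--\'Emery Ricci curvature}, Arch. Math. 93 (2009).

\bibitem[ZZ]{ZZ} Q.~S.~Zhang, M.~Zhu, \emph{New volume comparison results and applications to degeneration of Riemannian metrics}, arXiv:1605.09420.

\end{thebibliography}
\end{document}
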